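\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Tr}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathrm H}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Exponential relaxation to equilibrium for the three-dimensional Boltzmann--Enskog equation with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Boltzmann--Enskog equation for hard spheres in a three-dimensional periodic box. The initial datum has finite entropy and ten velocity moments, and is otherwise arbitrary. At every density, the solution approaches the set of equilibria with the same mass, momentum and energy, strongly in $L^1$. If the packing fraction is at most $0.22$, it converges to the uniform Maxwellian exponentially fast in relative entropy, at a rate that does not depend on the datum. No smallness, symmetry, regularity or a priori bound on the solution is assumed. The rate comes from a non-linear Lyapunov functional, in which the relative entropy is corrected by a moment of the truncated entropy variable. Estimates along free trajectories take the place of a maximum principle.
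\end{abstract}

{\small\noindent\textbf{Keywords:} Enskog equation, dense gases, large data, convergence to equilibrium, hypocoercivity, Lyapunov functional.}

\tableofcontents

\section{Introduction}

In Enskog's kinetic theory of a gas of hard spheres, the centres of two colliding particles lie one diameter apart \cite{CC}. When the correlation factor is constant, the model is called the Boltzmann--Enskog equation. In suitable units it reads
\begin{equation}\label{Eq}
\Tr f:=\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=f_0,
\end{equation}
with
\[
Q(f,g)(x,v)=\int_{\R^3}\int_{\Sp}(z\cdot n)_+\big(f(x,v')g(x-n,w')-f(x,v)g(x+n,w)\big)\,dn\,dw.
\]
Here $f(t,x,v)\ge0$ is the density of particles with velocity $v\in\R^3$ at the point $x\in\T:=(\R/L\mathbb Z)^3$, and $L>2$. A collision exchanges the normal components of the two velocities:
\[
z=v-w,\qquad v'=v-(z\cdot n)n,\qquad w'=w+(z\cdot n)n .
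\]
The diameter is the unit of length, and the correlation factor has been absorbed into $f$. After a Galilean transformation and a change of the unit of time we may also suppose that
\begin{equation}\label{norm}
\int_\T\int_{\R^3}(1,v,|v|^2)f_0\,dv\,dx=\varrho L^3(1,0,3),
\end{equation}
where $\varrho>0$ is the mean density.

For a function $g(x,v)$ we write
\[
g_*=g(x+n,w),\quad g'=g(x,v'),\quad g_*'=g(x+n,w'),\quad \Delta_cg=g'+g_*'-g-g_*,
\]
and we put $F=ff_*$, $F'=f'f_*'$. An integral without differentials is taken over those of the variables $x,v,w,n$ that occur in it. The collision $(v,w)\mapsto(v',w')$ preserves measure and reverses the sign of $z\cdot n$. The exchange of particles $(x,v,w,n)\mapsto(x+n,w,v,-n)$ preserves both measure and $z\cdot n$. Therefore
\begin{equation}\label{weak}
Q(f,f)=\iint\big((z\cdot n)_-F'-(z\cdot n)_+F\big)dn\,dw,\qquad
\int Q(f,f)g=\frac12\int(z\cdot n)_+F\,\Delta_cg .
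\end{equation}
In particular, mass is conserved locally, and momentum and energy are conserved globally.

The equation is also \emph{dissipative} \cite{Res,AC}. Let $\rho=\int f\,dv$, let $B$ be the unit ball, and let $U=\one_B*\rho$. The continuity equation and the divergence theorem give
\begin{equation}\label{TU}
\Tr U=\iint(z\cdot n)f_*\,dn\,dw .
\end{equation}
It follows, at first formally, that the \emph{entropy functional}
\[
\HH(f):=\int f\log f+\frac12\int\rho\,U
\]
satisfies $\frac{d}{dt}\HH(f)=-\D(f)$, where
\begin{equation}\label{D}
\D(f):=\frac12\int(z\cdot n)_+\Big(F\log\frac F{F'}-F+F'\Big)\ge\frac14\int|z\cdot n|\big(\sqrt{F'}-\sqrt F\big)^2 .
\end{equation}
Let $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The function $\rho(x)\mu(v)$ is a stationary solution whenever $\rho$ belongs to
\[
\mathcal R:=\{\rho>0:\ \rho\text{ has mean }\varrho,\ \ \log\rho+\one_B*\rho\text{ is constant}\}.
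\]
The uniform \emph{global equilibrium} is $M:=\varrho\mu$. The question is whether solutions of arbitrary size converge to equilibrium, and how fast.

The Cauchy problem has a long history. Small data were treated in \cite{TB,Cer}. Arkeryd \cite{Ark} developed an $L^1$ theory of existence and uniqueness for large data. Arkeryd and Cercignani \cite{AC} obtained global solutions in a box for data of finite mass, energy and entropy. Density-dependent correlation factors are considered in \cite{Pol}. To our knowledge, no rate of convergence to equilibrium has been proved for large data. Nor do we know of a time-uniform bound on a moment of order higher than two, which would identify the limiting temperature.

For the Boltzmann equation itself, renormalized solutions approach Maxwellians along subsequences \cite{Des,Lio}, with no rate and with a possible loss of energy. The published rates for general large data in three dimensions are conditional. Desvillettes and Villani \cite{DV} and Gualdani, Mischler and Mouhot \cite{GMM} assume time-uniform smoothness and moment bounds. He, Jiang, Kim, Lee and Park \cite{HJKLP} assume a time-uniform weighted $L^1_vL^\infty_x$ bound. Lee \cite{Lee} assumes pointwise upper and lower bounds and applies a transport estimate to $\log f$. In one space dimension, Zhu \cite{Zhu} has proved unconditional pointwise bounds on finite time intervals.

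We prove exponential convergence for \eqref{Eq} without assumptions of this kind. Hypocoercivity methods \cite{Her,Vil,DMS} recover the missing spatial dissipation by adding a corrector to the entropy. For the semiconductor Boltzmann equation, Toshpulatov \cite{Tos} built the corrector from a moment of the \emph{entropy variable}, that is, of the derivative of the entropy, instead of a moment of $f$. We follow this idea. Set
\[
b:=\frac{4\pi}3\varrho,\qquad W:=U-b,\qquad h:=\frac{fe^{W}}M .
\]
The entropy variable of \eqref{Eq} is $\log h$. By \eqref{weak} and \eqref{TU},
\begin{equation}\label{Th}
M\,\Tr h=e^{W}\iint(z\cdot n)_-(F'-F)\,dn\,dw .
\end{equation}
Thus the dissipation controls $\Tr h$, although it does not control $\Tr f$. Our Lyapunov functional is
\begin{equation}\label{E}
\mathrm E(f):=\HH(f)-\HH(M)+\delta\int_\T\nabla_x\phi\cdot J\,dx,\qquad -\Delta_x\phi=\alpha-\bar\alpha,
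\end{equation}
where $\delta>0$ is small, a bar denotes the mean over $\T$, and
\[
\psi:=\max\{-1,\min\{1,\log h\}\},\qquad \alpha:=\int\psi\mu\,dv,\qquad J:=\int\xi\psi\mu\,dv .
\]
Here $\av v=(1+|v|^2)^{1/2}$, and $\xi$ is the multiple of $v/\av v$ for which $\int\xi\otimes v\,\mu\,dv=\mathrm{Id}$.

In \cite{Tos} a maximum principle keeps the solution between two equilibria. None is available here, and the solution may be unbounded and have heavy tails. This is why we truncate $\log h$. The part of the entropy that the truncation misses is estimated in Lemmas \ref{tail} and \ref{heavy}. The latter uses the geometry of collisions at a distance to bound concentrated entropy by the dissipation.

Section 2 states the results, and Section 3 constructs the solution. Section 4 identifies its limit points. Sections 5 and 6 contain estimates on the relative entropy and on a projection operator. Section 7 combines them with \eqref{E} and completes the proof.

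\section{Main results}

We write $\|g\|_{L^1_k}=\int\av v^k|g|$ and $m_k(t)=\|f(t)\|_{L^1_k}$. For $I=[s,t]$ let
\[
\tn g_I:=\|g(s)\|_{L^1}+\int_I\big(\|\Tr g\|_{L^1}+\|g\|_{L^1_1}\big)d\tau .
\]
A \emph{solution} is a distributional solution $f\ge0$ of \eqref{Eq} with $\tn{\av v^2f}_I<\infty$ for all compact $I\subset[0,\infty)$. Lemma \ref{bil} shows that the gain and loss terms are then integrable. The Fourier multiplier of convolution with $\varrho\one_B$ is bounded below by $-\kappa b$, where
\[
\kappa:=-\min_{k>0}\frac{3(\sin k-k\cos k)}{k^3}=0.086\ldots
\]

\begin{theorem}\label{main}
Let $L>2$ and $\varrho>0$. Let $f_0\ge0$ satisfy \eqref{norm} and
\[
\int f_0\big(\av v^{10}+|\log f_0|\big)<\infty .
\]
\begin{enumerate}
\item[(i)] Equation \eqref{Eq} has a unique global solution. It conserves mass, momentum and energy, and
\begin{equation}\label{Hth}
\HH(f(t))+\int_s^t\D\,d\tau\le\HH(f(s)),\qquad0\le s\le t.
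\end{equation}
\item[(ii)] We have $\sup_{t\ge0}m_4(t)<\infty$ and $\displaystyle\lim_{t\to\infty}\inf_{\rho\in\mathcal R}\|f(t)-\rho\mu\|_{L^1_3}=0$.
\item[(iii)] Suppose that $\kappa be^b<1$. There are $\lambda>0$, depending only on $\varrho$ and $L$, and $C>0$, depending also on $f_0$, such that
\begin{equation}\label{decay}
\int f(t)\log\frac{f(t)}M+\|f(t)-M\|_{L^1_8}^2\le Ce^{-\lambda t},\qquad t\ge0 .
\end{equation}
\end{enumerate}
\end{theorem}

Part (i) is in the line of \cite{Ark,AC}. We prove it because we need its estimates. The new statements are (ii) and (iii).

When the correlation factor is one, the packing fraction is $\pi\varrho/6=b/8$. The condition in (iii) holds whenever this is at most $0.22$. It involves only the mean density and does not depend on the size of the box. The datum may contain vacuum and regions of unbounded density.

Some condition on $b$ is necessary in (iii). If $\kappa b>1$ and $L$ is large, there are a wave vector $k$ and a small $\eta>0$ such that $f_0=M(1+\eta\cos k\cdot x)$ has $\HH(f_0)<\HH(M)$. By \eqref{Hth} and lower semicontinuity, this solution does not converge to $M$. We do not claim that our threshold is sharp. The proof shows that, under the weaker condition $\kappa b<1$, every solution in Theorem \ref{main} that converges to $M$ satisfies \eqref{decay}.

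The constant $C$ is not explicit, because it depends on a time obtained by compactness. Our estimates are not uniform in the Boltzmann--Grad limit, and we do not treat density-dependent correlation factors.

\section{Existence and uniqueness}

We call a free trajectory $\tau\mapsto(x+\tau v,v)$ a \emph{line}, and give the set of lines the measure $dx\,dv$. Define
\[
\Lambda g(x,v):=\iint|z\cdot n||g_*|\,dn\,dw,\qquad
[g]_I:=\operatorname*{ess\,sup}_{x,v}\ \sup_{I'}\int_{I'}\Lambda g(\tau,x+\tau v,v)\,d\tau,
\]
where $I'$ runs over the subintervals of $I$ of length at most $1/\av v$. The change of variables in the next lemma is classical for this equation \cite{Cer,Ark}.

\begin{lemma}\label{bil}
Let $I=[s,t]$.
\begin{enumerate}
\item[(a)] We have $[g]_I\le C\tn g_I$ and $\int_I\int|f|\Lambda g\le2\tn f_I[g]_I$.
\item[(b)] Let $g\ge0$ be absolutely continuous along almost every line, with $\Tr g\ge-2g\Lambda f$. Then, with $C$ depending only on a bound for $[f]_I$,
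\[
\tn g_I\le C\Big(\|g(t)\|_{L^1}+\int_I\|g\|_{L^1_1}d\tau\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G(\tau)$ be the absolute value of a function along a line of velocity $v$. Cut $I$ into consecutive intervals $I_i$ of length $1/\av v$, the last possibly shorter. Then
\begin{equation}\label{line}
\sum_i\sup_{I_i}G\le2\Big(G(s)+\int_I|\dot G|+\av v\int_IG\Big).
\end{equation}
Applying this to $f$ and integrating over lines gives the second estimate in (a).

For the first estimate fix $x,v$ and $I'$. For given $w\ne v$, the map $(\tau,n)\mapsto y=x+\tau z+n$ has Jacobian $|z\cdot n|$. Hence
\[
\int_{I'}\Lambda g(\tau,x+\tau v,v)\,d\tau=\iint\sum_{\tau\in I':\ \operatorname{dist}(y-\tau z,x)=1}|g(\tau,y+\tau w,w)|\,dy\,dw .
\]
Use the partition associated with the velocity $w$. During $I'\cap I_i$ the point $y-\tau z$ covers a segment of length at most $2$. It therefore meets the unit spheres centred at $x+L\mathbb Z^3$ a bounded number of times, and \eqref{line} gives the claim.

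In (b) we have $G(\tau)\le CG(\tilde\tau)$ for $\tau\le\tilde\tau\le\tau+2/\av v$. Thus $\sup_{I_i}G\le CG(t)$ on the last two intervals, and $\sup_{I_i}G\le C\av v\int_{I_{i+1}}G$ on the others. It follows that
\[
G(s)+\int_IG\Lambda f\le C\Big(G(t)+\av v\int_IG\Big).
\]
Finally, $\int_I|\dot G|\le G(t)+2\int_I(\dot G)_-\le G(t)+4\int_IG\Lambda f$.
\end{proof}

Our approximations solve equations of the form
\begin{equation}\label{Eqa}
\Tr f=\iint\big((z\cdot n)_-a'F'-(z\cdot n)_+aF\big)dn\,dw .
\end{equation}
Here $0\le a\le1$ is invariant under the exchange of particles, and $a'$ is its value at $(v',w')$. The weak form in \eqref{weak} holds with $aF$ in place of $F$. Put $N(I):=\int_I\int|z\cdot n|F$, so that $\int_I\|\Tr f\|_{L^1}\le2N(I)$.

\begin{lemma}\label{count}
Let $f\ge0$ solve \eqref{Eqa} on $I=[s,t]$, conserve mass and energy, and satisfy $\tn f_I<\infty$ and $\int f(s)(\av v^2+|\log f(s)|)\le A$. For every $\eps\in(0,1]$ there are $K,\tau_0>0$, depending only on $\eps,A,L$, such that $|I|\le\tau_0$ implies
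\begin{gather}
N(I)+\tn{(f-K\one_{|v|\le K})_+}_I\le\eps,\label{split}\\
\tn{\av v^kf}_I\le C(A,L)\Big(m_k(t)+\int_Im_{k+1}\Big),\qquad k\ge0.\label{wt}
\end{gather}
\end{lemma}

\begin{proof}
Let $g=(f-K\one_{|v|\le K})_+$ and $\eta>0$. We have $\|g(s)\|_{L^1}\le A/\log K+A/K^2$. Hence $\tn g_I\le\eta+2N(I)$ if $K$ is large and $|I|$ is small. Since $\Lambda(K\one_{|v|\le K})\le C_K\av v$, Lemma \ref{bil}(a) gives
\[
N(I)\le\int_I\int g\Lambda g+2\int_I\int f\Lambda(K\one_{|v|\le K})\le C(\eta+2N(I))^2+2C_KA|I| .
\]
Take $\eta\le\eps/4$ with $9C\eta<1/2$, and then $\tau_0$ with $2C_KA\tau_0\le\eta/2$. The continuous function $N([s,\cdot\,])$ starts at zero and cannot reach $\eta$. This proves \eqref{split}. In particular $[f]_I\le C$, and \eqref{wt} is Lemma \ref{bil}(b) applied to $\av v^kf$.
\end{proof}

\begin{theorem}\label{existence}
Part (i) of Theorem \ref{main} holds. Moreover, $m_{10}$ is locally bounded, $\tn{\av v^9f}_I<\infty$ for compact $I$, and Lemma \ref{count} applies with the same $A$ for all $s\ge0$.
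\end{theorem}

\begin{proof}
\textbf{Step 1: Stability.} Let $f,\tilde f\ge0$ and $p=f-\tilde f$, with $\Tr p=Q(f,f)-Q(\tilde f,\tilde f)+R$ on $I=[s,t]$. Suppose that both functions satisfy \eqref{split} with a small $\eps$, and that $\tn{\av v^2(f+\tilde f)}_I\le C$. Then
\[
\int_I\int|p|\Lambda(f+\tilde f)\le C\eps\tn p_I+C_K\int_I\|p\|_{L^1_1},
\]
and consequently
\[
\tn p_I\le C\Big(\|p(s)\|_{L^1}+\int_I\|R\|_{L^1}+\int_I\|p\|_{L^1_1}\Big).
\]
Now test the equation with $g=\av v^2\operatorname{sign}p$. The collision terms contribute $\frac12\int(z\cdot n)_+p(f+\tilde f)_*\Delta_cg$, and $p\,\Delta_cg\le2|p|\av w^2$. By Lemma \ref{bil}(a), the time integral of this contribution is at most $C\tn p_I$. These estimates also hold on all initial subintervals of $I$, so Gr\"onwall's lemma yields
\begin{equation}\label{stab}
\sup_I\|p\|_{L^1_2}+\tn p_I\le C\Big(\|p(s)\|_{L^1_2}+\int_I\|R\|_{L^1_2}\Big).
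\end{equation}
Any solution satisfies \eqref{split} on a short interval starting at a given time, by absolute continuity of the integral. This proves uniqueness.

\textbf{Step 2: Approximation.} Let $f^j$ solve \eqref{Eqa} with
\[
a=a_j:=\one_{|v|^2+|w|^2\le j^2}\min\{1,j/F\},\qquad f^j(0)=\big(\min\{f_0,j\}+\mu/j\big)\one_{|v|\le j}.
\]
On non-negative functions in $L^\infty(\T\times\{|v|\le j\})$, the right-hand side of \eqref{Eqa} is bounded and locally Lipschitz, and $\Tr f^j\ge-f^j\Lambda f^j$. Hence $f^j$ exists globally. On bounded time intervals it lies between positive constants for $|v|\le j$. It conserves mass, momentum and energy, and, with $F=f^jf^j_*$,
\begin{equation}\label{Hj}
\frac d{dt}\int f^j\log f^j+\frac12\int(z\cdot n)_+a_j\Big(F\log\frac F{F'}-F+F'\Big)=\frac12\int(z\cdot n)_+a_j(F'-F).
\end{equation}
Lemma \ref{count} applies on an interval $I=[0,\tau_0]$ independent of $j$. By \eqref{split} and \eqref{Hj}, $\int f^j|\log f^j|$ is bounded on $I$ uniformly in $j$.

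Let $X=1+\sup_Im_{10}$. We have $\Delta_c\av v^{10}\le C(\av v^8\av w^2+\av v^2\av w^8)$, and $m_k\le CX^{(k-2)/8}$ for $2\le k\le10$. Lemma \ref{bil}(a) and \eqref{wt} give
\[
X\le1+m_{10}(0)+C\big(X^{6/8}+\tau_0X^{7/8}\big)\big(1+\tau_0X^{1/8}\big).
\]
We decrease $\tau_0$ so that $C\tau_0^2\le1/4$, which does not involve $m_{10}(0)$. Then $X\le2m_{10}(0)+C$.

\textbf{Step 3: Passage to the limit.} The error $R^j=\Tr f^j-Q(f^j,f^j)$ satisfies
\[
\int_I\|R^j\|_{L^1_2}\le2\int_I\int(1-a_j)|z\cdot n|F\,(\av v^2+\av w^2).
\]
The integrals $\int_I\int|z\cdot n|F\av v^3$ are bounded. Also, $F>j$ forces $f^j>\sqrt j$ or $f^j_*>\sqrt j$. By H\"older's inequality, the error tends to zero provided that $\int_I\int\one_{f^j>\sqrt j}f^j\Lambda f^j\to0$. To see this, put $g=(f^j)^2/(\sqrt j+f^j)$. Then $\one_{f^j>\sqrt j}f^j\le2g$ and $\Tr g\ge-2g\Lambda f^j$. The entropy and energy bounds give $\sup_I\|g\|_{L^1_1}\to0$, so Lemma \ref{bil} applies.

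By \eqref{stab}, $f^j$ converges in $C(I;L^1_2)$ and in $\tn\cdot_I$. By Lemma \ref{bil}(a), the products $F$ and $F'$ converge in $L^1$ with weight $|z\cdot n|$. The limit $f$ is therefore a conservative solution with $m_{10}$ bounded. The right-hand side of \eqref{Hj} converges in $L^1(I)$ to $-\frac12\int(z\cdot n)F$, which equals $-\frac{d}{dt}\frac12\int\rho U$ by \eqref{TU}. Lower semicontinuity and Fatou's lemma give \eqref{Hth} for $s=0$ and $t\in I$.

Since $0\le U\le\varrho L^3$, the conservation laws and \eqref{Hth} bound $\int f(\av v^2+|\log f|)$ in terms of $f_0$. We can thus repeat the construction with a fixed time step. Starting it at an arbitrary time $s$ and using uniqueness gives \eqref{Hth} in general. The weighted bound follows from \eqref{wt}.
\end{proof}

\section{Entropy variable and limit points}

In this section constants may depend on $f_0$. The first lemma adapts the compactness argument of \cite{Des,Lio} to the variable $h$. We use the averaging lemma of \cite{GLPS}: if $q_k$ and $\Tr q_k$ are bounded in $L^2$ on bounded time intervals, then $\int q_kg\,dv$ is relatively compact in $L^2_{\rm loc}(dt\,dx)$ for each $g\in C_c^\infty(\R^3)$. By approximation, the same is true of $\mathcal Kq_k$ for any compact operator $\mathcal K$ from $L^2(\R^3_v)$ to a Hilbert space.

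\begin{lemma}\label{limit}
There is $\theta_0>0$ with the following property. Every sequence $t_k\to\infty$ has a subsequence along which $f(t_k)$ converges in $L^1$ to $\rho_\infty(x)\theta^{-3/2}\mu(v/\sqrt\theta)$, for some $\rho_\infty\in\mathcal R$ and $\theta\in[\theta_0,1]$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The limit equation.} The functions $Mh(t)=f(t)e^{W(t)}$ are uniformly integrable and tight, with mass bounded below. Put $q_k(t,x,v)=\sqrt{Mh}\,(t_k,x-tv,v)$. Along a subsequence $q_k(t)\rightharpoonup q(t)$ in $L^2$ for all $t$, where $q\ge0$, $q\ne0$ and $\Tr q=0$.

Let $I\subset[0,\infty)$ be compact. Since $\D$ is integrable in time and $N(t_k+I)\le C_I$, \eqref{D} and \eqref{Th} give
\[
\int_{t_k+I}\|M\Tr h\|_{L^1}\le C_I\Big(\int_{t_k+I}\D\Big)^{1/2}\to0 .
\]
Hence $\sqrt{Mh}\,(t_k+t)-q_k(t)\to0$ in $L^2$, locally uniformly in $t$. Set $p_k=e^{-|v|^2}q_k$ and $p=e^{-|v|^2}q$. Then
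\begin{equation}\label{pp}
\int_I\int|p_kp_{k*}-p_k'p_{k*}'|\to0 .
\end{equation}
Indeed, we may replace $q_k$ by $\sqrt{Mh}\,(t_k+\cdot)$. The region $|z\cdot n|\ge\eta$ is then controlled by \eqref{D} and the Cauchy--Schwarz inequality. The region $|z\cdot n|<\eta$ contributes $O(\eta)$, because $2\sqrt F\le f+f_*$.

Let $\mathsf X$ and $\mathsf R$ be the X-ray and Radon transforms in $v$, and let $c_k=\int p_k\,dv$. Integrating in $w$ inside the absolute value in \eqref{pp}, we get
\[
p_k(t,x,v)\,c_k(t,x+n)-\mathsf Xp_k(t,x;v+\R n)\ \mathsf Rp_k(t,x+n;v+n^\perp)\to0\quad\text{in }L^1 .
\]
The operators $\mathsf X^*\mathsf X$ and $\mathsf R^*\mathsf R$ are convolutions with multiples of $|v|^{-2}$ and $|v|^{-1}$. Thus $g\mapsto\mathsf X(e^{-|v|^2}g)$ and $g\mapsto\mathsf R(e^{-|v|^2}g)$ are compact on $L^2$. By the averaging lemma, $c_k$, $\mathsf Xp_k$ and $\mathsf Rp_k$ converge strongly in $L^2_{\rm loc}$. With $c=\int p\,dv$ we conclude that, in $L^1_{\rm loc}$,
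\begin{equation}\label{fact}
p_k(t,x,v)c(t,x+n)\to p(t,x,v)c(t,x+n)=\mathsf Xp(t,x;v+\R n)\ \mathsf Rp(t,x+n;v+n^\perp).
\end{equation}

\textbf{Step 2: Classification.} Call $(t,x)$ active if $c(t,x)>0$ and $c(t,x+n)>0$ for a set of $n$ of positive measure. At almost every active point, and for almost all such $n$, \eqref{fact} expresses $p(t,x,\cdot)$ as a function of $v\cdot n$ times a function of $v-(v\cdot n)n$. The Laplace transform of $p(t,x,\cdot)$ is finite everywhere, and these $n$ are eigenvectors of the Hessian of its logarithm. This Hessian is therefore a scalar matrix at every point, and equality of mixed third derivatives makes it constant. So $p(t,x,\cdot)$ is an isotropic Gaussian.

By the Riemann--Lebesgue lemma, $c(t)\rightharpoonup\bar c>0$ in $L^2(\T)$ as $t\to\infty$. Averaging over unit spheres is compact on $L^2(\T)$, so $\iint c(t,x)c(t,x+n)\,dn\,dx>0$ for large $t$. Hence there are a time $t_0$ and a set of $x$ of positive measure on which $p(t_0,x,\cdot)>0$. Free transport then gives $c>0$ almost everywhere, and almost every point is active.

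Lift the lines to $\R^3$ and parametrize them by their positions at two generic times. The function $\log p$ is a polynomial of degree at most two in each position separately, so it is a polynomial. Being periodic in $x$, it does not depend on $x$. Thus the integrable function $q^2$ is a Maxwellian independent of $t$ and $x$.

\textbf{Step 3: Strong convergence.} Since $c>0$, \eqref{fact} shows that $q_k\to q$ locally in measure. As these functions are constant along lines, the same holds at $t=0$. Uniform integrability and tightness give $Mh(t_k)\to q^2$ in $L^1$. The functions $W(t_k)$ are bounded and equicontinuous, so a subsequence converges uniformly to some $W_\infty$. Hence $f(t_k)\to e^{-W_\infty}q^2$ in $L^1$, and the density of the limit belongs to $\mathcal R$. The conservation laws show that the limit has zero momentum and temperature at most $1$. The entropy bound gives the lower bound on the temperature.
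\end{proof}

\begin{lemma}\label{partii}
Part (ii) of Theorem \ref{main} holds. If $\kappa be^b<1$, then $\mathcal R=\{\varrho\}$.
\end{lemma}

\begin{proof}
Every element of $\mathcal R$ is at least $\varrho e^{-\varrho L^3}$. By Lemma \ref{limit} there is $c_0>0$ such that $g=(c_0\one_{|v|\le1}-f)_+$ tends to zero in $L^1$. By \eqref{split}, $\tn g_I$ is as small as we wish if $I=[s,t]$ is short and $s$ is large. From \eqref{weak},
\[
m_4(t)-m_4(s)=\int_I\int(z\cdot n)_+F\big(\av v^2\av w^2-\av{v'}^2\av{w'}^2\big).
\]
By Lemma \ref{bil}(a) and \eqref{wt}, the first term is at most $C(1+\int_Im_3)^2\le C+C|I|\int_Im_4$. In the second term we use $f_*\ge c_0\one_{|w|\le1}-g_*$ and
\[
\iint_{|w|\le1}(z\cdot n)_+\min\{\av{v'}^2\av{w'}^2,\av v^3\}\,dn\,dw\ge c\av v^4 .
\]
That term is therefore at most $-c\int_Im_4+C\tn g_I(m_3(t)+\int_Im_4)$. Thus there is $\tau_1>0$ such that, for large $s$ and $s\le t\le s+\tau_1$,
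\[
m_4(t)-C\sqrt{m_4(t)}-C+c\int_s^tm_4\le m_4(s).
\]
We first use this to bound $m_4$ from below on $[t-\tau_1,t]$, and then take $s=t-\tau_1$. The result is
\[
(1+c\tau_1)\big(m_4(t)-C\sqrt{m_4(t)}-C\big)\le m_4(t-\tau_1).
\]
Hence $m_4(t)\le\max\{C',m_4(t-\tau_1)\}$ for large $t$, and $m_4$ is bounded. The convergence in Lemma \ref{limit} therefore holds in $L^1_3$, and conservation of energy gives $\theta=1$. This proves (ii).

Let $\rho=\zeta e^{-U}\in\mathcal R$. Since $\bar U=b$, Jensen's inequality gives $\rho\le\zeta\le\varrho e^b$. Consequently
\[
0=\varrho\int(\rho-\varrho)(\log\rho-\log\varrho+U-b)\ge(e^{-b}-\kappa b)\int(\rho-\varrho)^2,
\]
which proves the last assertion.
\end{proof}

\section{Relative entropy}

From now on we assume that $\kappa b<1$ and that $f(t)\to M$ in $L^1_3$. By Lemma \ref{partii}, this is so under the hypothesis of (iii). \emph{In the rest of the proof, the constants $c$ and $C$ depend only on $\varrho$ and $L$.} Define
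\[
u:=\frac fM-1,\qquad\Phi(u):=\sqrt{1+u^2}-1,\qquad Y_k(t):=\int\av v^kM\Phi(u).
\]
The function $\Phi$ is even, convex, $1$-Lipschitz and comparable to $\min\{|u|,u^2\}$. It satisfies $\Phi(2u)\le4\Phi(u)$ and
\begin{equation}\label{young}
A\min\{1,|u_1|\}\,|u_2|\le C\big(\Phi(u_1)+A^2\Phi(u_2)\big),\qquad A\ge1 .
\end{equation}

For $|I|\le1$, the equation and Lemma \ref{bil}(a) give
\[
\tn{Mu}_I\le C\sup_I\|Mu\|_{L^1_1}+C\tn{Mu}_I^2 .
\]
By continuity in the right endpoint of $I$, for each $\eps>0$ there is a time $t_\eps$ such that
\begin{equation}\label{small}
\tn{Mu}_I+\sup_IY_3\le\eps\qquad\text{for all }I\subset[t_\eps,\infty)\text{ with }|I|\le1 .
\end{equation}
Below, $\eps$ is sufficiently small in terms of $\varrho$ and $L$, and all times are at least $t_\eps$. In particular,
\begin{equation}\label{Wb}
\|W\|_{L^\infty}\le\|Mu\|_{L^1}\le C\sqrt{Y_0},\qquad[f]_I\le C .
\end{equation}
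By the conservation laws, the \emph{relative entropy} is
\begin{equation}\label{rel}
\HH(f|M):=\HH(f)-\HH(M)=\int f\log\frac fM+\frac12\int(\rho-\varrho)W .
\end{equation}
The last term is $O(Y_0)$, so it tends to zero. Hence \eqref{Hth} gives $\HH(f(t)|M)\ge0$.

We first treat large velocities. The angular average used here is the Povzner constant that also appears in \cite{GMM}.

\begin{lemma}\label{tail}
For $I=[s,t]$ with $|I|\le1$, put $S(I):=Y_8(s)+\int_IY_1$. There is $\gamma=\gamma(\varrho,L)<1$ such that
\begin{equation}\label{Y8}
\sup_IY_8+\tn{\av v^8M\Phi(u)}_I\le CS(I),\qquad Y_8(s+1)\le\gamma Y_8(s)+C\int_s^{s+1}Y_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu(v)=\iint(z\cdot n)_+M_*\,dn\,dw$, which is comparable to $\av v$. Then $M\Tr u=\nu M(Pu-u)+R$, where
\[
\nu Pu=\iint(z\cdot n)_-M_*(u'+u_*')\,dn\,dw,\qquad R=Q(Mu,Mu)-M\iint(z\cdot n)_+M_*u_*\,dn\,dw .
\]
Write $\dot\Phi$ for the derivative of $\Phi$. Convexity and the doubling property give
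\[
\dot\Phi(u)(Pu-u)\le\Phi(Pu)-\Phi(u)\le2P\Phi(u)-\Phi(u).
\]
By the two symmetries behind \eqref{weak},
\[
\int\av v^8\nu M\,P\Phi(u)=\int M\Phi(u)\iint(z\cdot n)_+M_*\big(\av{v'}^8+\av{w'}^8\big)dn\,dw .
\]
As $|v|\to\infty$, the inner integral divided by $\nu\av v^8$ tends to
\[
\int_0^{\pi/2}2\sin\vartheta\cos\vartheta\,(\sin^8\vartheta+\cos^8\vartheta)\,d\vartheta=\frac25<\frac12 .
\]
Therefore
\[
\int\av v^8\nu M\dot\Phi(u)(Pu-u)\le-cY_9+CY_0 .
\]
By \eqref{young} with $A=1$, the integral of the absolute value of the same expression is at most $CY_9$.

For the remainder we use $|\dot\Phi(u)|\le\min\{1,|u|\}$ and $|u|\le\min\{1,|u|\}+C\Phi(u)$. Together with \eqref{young} for $A=\av v^9$, these give
\begin{align*}
\int\av v^8|\dot\Phi(u)R|&\le C\int|z\cdot n|MM_*\av v^8\big(\min\{1,|u|\}+\Phi(u)\big)|u_*|\\
&\le CY_1+C\int\av v^8M\Phi(u)\,\Lambda(Mu).
\end{align*}
By Lemma \ref{bil}(a) and \eqref{small}, the time integral of the last term is at most $C\eps\tn{\av v^8M\Phi(u)}_I$. This norm is finite by Theorem \ref{existence}. Absorbing, we obtain first $\tn{\av v^8M\Phi(u)}_I\le C(Y_8(s)+\int_IY_9)$ and then
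\begin{equation}\label{Y9}
Y_8(t)+c\int_s^tY_9\le(1+C\eps)Y_8(s)+C\int_s^tY_1 .
\end{equation}
This proves the first estimate in \eqref{Y8}. Applying \eqref{Y9} on $[\tau,s+1]$ and integrating over $\tau\in[s,s+1]$ gives
\[
\int_s^{s+1}Y_9\ge\frac12Y_8(s+1)-C\int_s^{s+1}Y_1 .
\]
Inserting this into \eqref{Y9} proves the second estimate.
\end{proof}

We turn to the large values of $f$. We show that a particle located where $f$ is very large usually collides into a pair of states where the product $F'$ is much smaller than $F$. The multilinear changes of variables are of the kind used for $k$-plane transforms \cite{Dru}.

\begin{lemma}\label{heavy}
There is $K_0=K_0(\varrho,L)\ge3$ such that
\[
Z(s):=\int f(s)\log f(s)\,\one_{f(s)\ge K_0e^{|v|^2}}
\]
satisfies
\begin{equation}\label{Z}
Z(s)\le C\int_s^{s+1}\D+C\eps\sup_{[s,s+1]}Y_0,\qquad\HH(f|M)\le C(Y_2+Z).
\end{equation}
\end{lemma}

\begin{proof}
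Let $I=[s,s+1]$ and $y=\sup_IY_0\le\eps$. Since $f\le CM\Phi(u)$ where $f\ge2M$,
\begin{equation}\label{cheb}
|\{f(\tau)>A\}|\le Cy/A\qquad\text{for }\tau\in I,\ A\ge2\max M .
\end{equation}
Let $\ell\ge K_0/2$ be a power of two. Let $\Sigma_\ell$ be the set of lines with $\ell\le f(s)<2\ell$ and $\av v\le V:=(1+\log\ell)^{1/2}$. These sets are disjoint, and $Z(s)\le C\sum_\ell|\Sigma_\ell|\,\ell\log\ell$.

Fix a line $(x(\tau),v)$ in $\Sigma_\ell$. By \eqref{Wb}, $f\ge c\ell$ on it for $\tau\in I_v:=[s,s+1/\av v]$. Let $\mathbb P$ be the uniform probability on
\[
\{(\tau,n,w):\ \tau\in I_v,\ |w|\le1,\ z\cdot n\ge\av v/4\}.
\]
The admissible pairs $(n,w)$ have measure at least $c$. Hence
\begin{equation}\label{dP}
d\mathbb P\le C\av v\,d\tau\,dn\,dw\le C(z\cdot n)_+\,d\tau\,dn\,dw
\end{equation}
on this set. Consider the events
\[
B_0=\{f_*<M_*/2\},\qquad B_1=\{f'>\ell^{0.55}\},\qquad B_2=\{f_*'>\ell^{0.4}\}.
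\]
By \eqref{dP} and \eqref{small}, $\mathbb P(B_0)\le C[Mu]_I\le C\eps\le1/4$.

\emph{The event $B_1$.} Let $e_1(\tau,x)=|\{v:f(\tau,x,v)>\ell^{0.55}\}|$. Given $\tau$, the law of $v'$ has bounded density, because $n$ and $z\cdot n\ge1/4$ are polar coordinates for $v-v'$. The conditional probability of $B_1$ is thus at most $\min\{1,Ce_1(\tau,x(\tau))\}$. If $\mathbb P(B_1)>1/8$, then $e_1(\tau,x(\tau))\ge c$ on a set of times of measure at least $c/V$, so that
\[
\int_I\int_I|\tau_1-\tau_2|^3e_1(\tau_1,x(\tau_1))\,e_1(\tau_2,x(\tau_2))\,d\tau_1d\tau_2\ge cV^{-5}.
\]
On lines with $\av v\le V$, the map to $(x(\tau_1),x(\tau_2))\in\T\times\T$ has Jacobian $|\tau_1-\tau_2|^3$ and multiplicity at most $CV^3$. We integrate over lines and use \eqref{cheb}. The lines of $\Sigma_\ell$ with $\mathbb P(B_1)>1/8$ have measure at most $CV^8y^2\ell^{-1.1}$.

\emph{The event $B_2$.} Let $e_2(\tau,x)$ be the volume of $\{w:f(\tau,x,w)>\ell^{0.4}\}$. Let $\mathcal A(\tau,x,n,p)$ be the area of the section of this set by the plane $w\cdot n=p$, so that $\int\mathcal A\,dp=e_2$. The velocity $w'$ has normal component $v\cdot n$ and the same tangential component as $w$. Hence
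\[
\mathbb P(B_2)\le C\av v\int_{I_v}\int\min\{1,\mathcal A(\tau,x(\tau)+n,n,v\cdot n)\}\,dn\,d\tau .
\]
Suppose that $\mathbb P(B_2)>1/8$. For a set of times of measure at least $c/V$, the integrand is then at least $c$ on a set of $n$ of measure at least $c$. The measure of the set of triples with $|\det(n_1,n_2,n_3)|\le\eta$ tends to zero with $\eta$. It follows that
\[
\int_I\int_{(\Sp)^3}\det(n_1,n_2,n_3)^2\prod_{i=1}^3\mathcal A(\tau,x(\tau)+n_i,n_i,v\cdot n_i)\,dn_1dn_2dn_3\,d\tau\ge c/V .
\]
We integrate over lines, parametrized for each $\tau$ by $(x,v)=(x(\tau),v)$. The map $v\mapsto(v\cdot n_i)_{i\le3}$ has Jacobian $|\det(n_1,n_2,n_3)|$. So does the map $(x,n_1,n_2,n_3)\mapsto(x+n_i)_{i\le3}$. The latter has bounded multiplicity almost everywhere, since three distinct points of $\R^3$ lie on at most two unit spheres. The resulting integral is at most $C\int_I(\int e_2\,dx)^3d\tau$. By \eqref{cheb}, the lines of $\Sigma_\ell$ with $\mathbb P(B_2)>1/8$ have measure at most $CVy^3\ell^{-1.2}$.

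On every other line of $\Sigma_\ell$, none of the three events occurs with probability at least $1/2$. In that case $F\ge c\ell$ and $F'\le\ell^{0.95}$, so $F\log(F/F')-F+F'\ge c\ell\log\ell$ if $K_0$ is large. Using \eqref{dP} and summing over $\ell$, we find
\[
Z(s)\le C\int_I\D+Cy^2\sum_\ell\ell^{-0.1}(\log\ell)^5 .
\]
The sum over powers of two converges, which proves the first estimate.

For the second, $f\log(f/M)-f+M$ is at most $C\av v^2M\Phi(u)$ where $f<K_0e^{|v|^2}$, and at most $Cf\log f$ elsewhere. It remains to use \eqref{rel} and \eqref{Wb}.
\end{proof}

\section{Projection operator}

Define $\Pi g(x):=\int g(x,v)\mu\,dv$. Collisions at a distance transfer momentum and energy in space. As a result, the density is the only local quantity that the dissipation does not control.

We use the coercivity of the linearized hard-sphere Boltzmann operator \cite{Mou}. If $\Pi_0$ is the orthogonal projection of $L^2(\mu\,dv)$ onto the span of $1,v_1,v_2,v_3,|v|^2$, then for $g\in L^2(\av v\mu\,dv)$,
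\begin{equation}\label{gap}
\int|z\cdot n|\mu\mu_*\big(g(v')+g(w')-g(v)-g(w)\big)^2\ge c\int\av v\mu\,(g-\Pi_0g)^2 .
\end{equation}

\begin{lemma}\label{coer}
Let $\mathcal Q(g):=\int|z\cdot n|\mu\mu_*(\Delta_cg)^2$. For $g\in L^2(\av v\mu\,dx\,dv)$,
\[
\int\av v\mu\,(g-\Pi g)^2\le C\mathcal Q(g)+C\Big|\int vg\mu\Big|^2+C\Big|\int(|v|^2-3)g\mu\Big|^2 .
\]
\end{lemma}

\begin{proof}
Fix $x$, $n$, $p=v\cdot n$ and $q=w\cdot n$. Let $d_x(v_\perp)=g(x,v_\perp+qn)-g(x,v_\perp+pn)$. Then $\Delta_cg=d_x(v_\perp)-d_{x+n}(w_\perp)$. For independent standard Gaussians $v_\perp,w_\perp$ in $n^\perp$,
\[
\mathbb E\big(d_x(v_\perp)-d_{x+n}(w_\perp)\big)^2\ge\operatorname{Var}d_x=\tfrac12\mathbb E\big(d_x(v_\perp)-d_x(w_\perp)\big)^2 .
\]
The last difference is the one in \eqref{gap} for the function $g(x,\cdot)$. Hence $\int\av v\mu(g-\Pi_0g)^2\le C\mathcal Q(g)$. Since $\mathcal Q$ is bounded on $L^2(\av v\mu)$, we also get $\mathcal Q(\Pi_0g)\le C\mathcal Q(g)$.

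Write $\Pi_0g=\Pi g+\beta(x)\cdot v+\zeta(x)(|v|^2-3)$. Then
\[
\Delta_c\Pi_0g=(q-p)\big(\beta(x)-\beta(x+n)\big)\cdot n+(q^2-p^2)\big(\zeta(x)-\zeta(x+n)\big).
\]
The two terms are orthogonal by parity. Parseval's identity gives
\[
\mathcal Q(\Pi_0g)\ge c\sum_{k\ne0}\int_{\Sp}(1-\cos k\cdot n)\big(|\hat\beta(k)\cdot n|^2+|\hat\zeta(k)|^2\big)dn .
\]
The matrix $\int(1-\cos k\cdot n)\,n\otimes n\,dn$ is positive definite for $k\ne0$ and tends to $\frac{4\pi}3\mathrm{Id}$ as $|k|\to\infty$. It is therefore uniformly positive on $(2\pi/L)\mathbb Z^3\setminus\{0\}$. This controls $\beta-\bar\beta$ and $\zeta-\bar\zeta$. The means $\bar\beta,\bar\zeta$ are multiples of the two moments in the statement.
\end{proof}

We apply this to the square-root fluctuation, as in the theory of hydrodynamic limits \cite{GSR}. Put
\[
r:=\sqrt h-1,\qquad\Theta:=\sqrt{h'h_*'}-\sqrt{hh_*},\qquad\mathcal M(t):=\int\av vM(r-\Pi r)^2 .
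\]
We have $F=MM_*e^{-W-W_*}hh_*$ and $F'=MM_*e^{-W-W_*}h'h_*'$. Moreover, $\Phi(u)$ is comparable to $(\sqrt{1+u}-1)^2$ for $u\ge-1$. Thus
\begin{equation}\label{r}
\int|z\cdot n|MM_*\Theta^2\le C\D,\qquad r^2\le C(\Phi(u)+W^2),\qquad\Phi(u)\le C(r^2+W^2).
\end{equation}
In particular, \eqref{Wb} gives $\int\av v^kMr^2\le CY_k$ for $0\le k\le2$. Since $\psi$ is a Lipschitz function of $r$ and $\alpha=\Pi\psi$,
\begin{equation}\label{psi}
\int\mu\psi^2\le CY_0,\qquad\int\mu(\psi-\alpha)^2\le C\mathcal M .
\end{equation}

\begin{lemma}\label{micro}
For $|I|\le1$ we have $\int_I\mathcal M\le C\int_I\D+C\eps S(I)$.
\end{lemma}

\begin{proof}
We have $\Delta_cr=\Theta+rr_*-r'r_*'$. By \eqref{r}, \eqref{Wb} and Lemma \ref{bil}(a),
\[
\int_I\int|z\cdot n|MM_*r^2r_*^2\le C\tn{M\Phi(u)}_I^2+C\int_IY_0Y_1\le C\eps S(I).
\]
In the last step one factor $\tn{M\Phi(u)}_I$ is bounded by $\tn{Mu}_I\le\eps$, and the other by \eqref{Y8}. The term $r'r_*'$ gives the same integral. Hence $\int_I\mathcal Q(r)\le C\int_I\D+C\eps S(I)$.

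Let $g$ be one of $v_1,v_2,v_3,|v|^2-3$. We have $u=e^{-W}-1+e^{-W}(2r+r^2)$ and $\int gM\,dv=0$. The conservation laws therefore give $\int gMe^{-W}(2r+r^2)=0$. It follows that
\[
\Big|\int gMr\Big|\le C\|W\|_{L^\infty}\sqrt{Y_0}+CY_2\le CY_2 .
\]
Since $Y_2^2\le Y_1Y_3\le\eps Y_1$, Lemma \ref{coer} completes the proof.
\end{proof}

\begin{lemma}\label{macro}
We have $Y_1\le C\big(\|\alpha-\bar\alpha\|_{L^2(\T)}^2+\mathcal M+Z\big)$.
\end{lemma}

\begin{proof}
We have $|h-1-\psi|\le Cr^2$ and $u=he^{-W}-1$. With \eqref{Wb}, this gives
\[
\big\|\rho/\varrho-1-\alpha+W\big\|_{L^1(\T)}\le CY_0 .
\]
Both $\rho/\varrho-1$ and $W$ have mean zero, so $|\bar\alpha|\le CY_0$. Convolving with $\varrho\one_B$ gives
\[
\|W+\varrho\one_B*W-\varrho\one_B*\alpha\|_{L^\infty}\le CY_0 .
\]
The multiplier acting on $W$ is at least $1-\kappa b>0$. Together with \eqref{psi}, we obtain
\begin{equation}\label{Wpsi}
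\|W\|_{L^2}^2+\int\mu\psi^2\le C\big(\|\alpha-\bar\alpha\|_{L^2}^2+\mathcal M+Y_0^2\big).
\end{equation}
Next, \eqref{r} gives $Y_1\le C(\mathcal M+\int Mr^2+\|W\|_{L^2}^2)$. We split $\int Mr^2$ into three parts. The region $|v|>R$ contributes at most $CY_1/R$. The region $f\ge K_0e^{|v|^2}$ contributes at most $CZ$. In the remaining region $h\le C_R$, and so $|r|\le C_R|\psi|$. We fix $R$ so large that the first contribution can be absorbed. We then apply \eqref{Wpsi} and absorb $C_RY_0^2\le C_R\eps Y_1$.
\end{proof}

\section{Lyapunov functional}

Let $\mathcal C(t):=\int_\T\nabla_x\phi\cdot J\,dx$, so that $\mathrm E(f)=\HH(f|M)+\delta\mathcal C$.

\begin{lemma}\label{corr}
We have $|\mathcal C|\le CY_0$ and, in the time-integrated sense,
\begin{equation}\label{dC}
\frac{d\mathcal C}{dt}\le-cY_1+C(\D+\mathcal M+Z).
\end{equation}
\end{lemma}

\begin{proof}
Write $\nabla_x\phi=\mathcal G\alpha$. The operator $\mathcal G$ is convolution with an integrable kernel of mean zero. It is bounded on $L^2(\T)$ and on $L^\infty(\T)$, and $\nabla_x\mathcal G$ is bounded on $L^2(\T)$. The first assertion follows from \eqref{psi}.

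By \eqref{Th},
\[
\Tr h=\iint(z\cdot n)_-M_*e^{-W_*}\,\Theta\,\big(\Theta+2\sqrt{hh_*}\big)\,dn\,dw .
\]
Since $\Tr\psi$ vanishes unless $1/e\le h\le e$,
\[
|\Tr\psi|\le C\iint|z\cdot n|M_*\big(|\Theta|+\Theta^2+|\Theta||r_*|\big)dn\,dw .
\]
Therefore $\int|\Tr\psi|\mu\,dv\le\sigma_1+\sigma_2$, where $\sigma_1$ comes from the term $|\Theta|$ and $\sigma_2$ from the other two. By \eqref{r} and the Cauchy--Schwarz inequality,
\[
\|\sigma_1\|_{L^2(\T)}^2\le C\D,\qquad\|\sigma_2\|_{L^1(\T)}\le C\big(\D+\sqrt{\D Y_1}\big).
\]
The moments of $\psi$ satisfy
\begin{align*}
\partial_t\alpha+\operatorname{div}_x\int v(\psi-\alpha)\mu\,dv&=\int\Tr\psi\,\mu\,dv,\\
\partial_tJ+\nabla_x\alpha+\operatorname{div}_x\int\xi\otimes v\,(\psi-\alpha)\mu\,dv&=\int\xi\,\Tr\psi\,\mu\,dv .
\end{align*}
By \eqref{psi}, the two fluxes and $J=\int\xi(\psi-\alpha)\mu\,dv$ have $L^2$ norm at most $C\sqrt{\mathcal M}$. Because $\psi$ and $\xi$ are bounded, so are $\mathcal G\alpha$ and $\mathcal G^*J$. Hence
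\begin{align*}
\int\partial_t\nabla_x\phi\cdot J&\le C\sqrt{\mathcal M}\big(\sqrt{\mathcal M}+\|\sigma_1\|_{L^2}\big)+C\|\sigma_2\|_{L^1},\\
\int\nabla_x\phi\cdot\partial_tJ&\le-\|\alpha-\bar\alpha\|_{L^2}^2+C\|\alpha-\bar\alpha\|_{L^2}\big(\sqrt{\mathcal M}+\|\sigma_1\|_{L^2}\big)+C\|\sigma_2\|_{L^1}.
\end{align*}
To justify this computation, mollify both moment equations in $x$, integrate in time and pass to the limit. None of the error bounds increases under mollification. Adding the two estimates, we get
\[
\frac{d\mathcal C}{dt}\le-\frac12\|\alpha-\bar\alpha\|_{L^2}^2+C\big(\mathcal M+\D+\sqrt{\D Y_1}\big).
\]
Lemma \ref{macro} and Young's inequality now give \eqref{dC}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Parts (i) and (ii) were proved in Theorem \ref{existence} and Lemma \ref{partii}. For (iii), let $t\ge t_\eps$ and $t'=t+k$ with $k\in\mathbb N$.

\textbf{Step 1: Estimate for the error terms.} Iterating the second inequality in \eqref{Y8} gives
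\begin{equation}\label{sum}
\sum_{i=0}^kS([t+i,t+i+1])\le CY_8(t)+C\int_t^{t'+1}Y_1 .
\end{equation}
By Lemmas \ref{tail}, \ref{heavy} and \ref{micro},
\begin{equation}\label{err}
\int_t^{t'}(\mathcal M+Z)\le C\int_t^{t'+1}\D+C\eps\Big(Y_8(t)+\int_t^{t'+1}Y_1\Big).
\end{equation}

\textbf{Step 2: Estimate for $\mathrm E(f)$.} We combine \eqref{Hth}, \eqref{dC} and \eqref{err}. Fix $\delta$ so small that the dissipation in \eqref{Hth} absorbs $C\delta\int_t^{t'}\D$. Fix $\eps$ so small that the negative term in \eqref{dC} absorbs $C\eps\int_t^{t'}Y_1$. Both choices depend only on $\varrho$ and $L$. We obtain
\[
\mathrm E(f(t'))+c\delta\int_t^{t'}Y_1\le\mathrm E(f(t))+CY_8(t)+C\int_{t'}^{t'+1}(\D+Y_1).
\]
As $k\to\infty$, the last integral tends to zero, and $\mathrm E(f(t'))\ge-CY_0(t')\to0$. Since $|\mathcal C|\le CY_0$, we conclude that
\begin{equation}\label{intY}
\int_t^\infty(Y_1+\D)\le C\big(\HH(f(t)|M)+Y_8(t)\big).
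\end{equation}

\textbf{Step 3: Gr\"onwall's inequality.} By \eqref{Y8}, \eqref{sum} and \eqref{err}, the right-hand side of \eqref{intY} also bounds $\int_t^\infty(Y_8+Z)$, up to a constant. The second estimate in \eqref{Z} then gives
\[
G(t):=\int_t^\infty\big(\HH(f|M)+Y_8\big)d\tau\le C_*\big(\HH(f(t)|M)+Y_8(t)\big)=-C_*\dot G(t)
\]
for almost every $t\ge t_\eps$, with $C_*=C_*(\varrho,L)$. Hence $G(t)\le G(t_\eps)e^{-\lambda(t-t_\eps)}$ with $\lambda=1/C_*$.

The relative entropy is non-increasing. Using this, and \eqref{Y8} on $[\tau,t+1]$ averaged over $\tau\in[t,t+1]$, we get
\[
\HH(f(t+1)|M)+Y_8(t+1)\le CG(t).
\]
Finally,
\[
\int f\log\frac fM\le\HH(f|M)+CY_0,\qquad\|f-M\|_{L^1_8}\le C\big(\sqrt{Y_0}+Y_8\big).
\]
This proves \eqref{decay} for $t\ge t_\eps+1$. On $[0,t_\eps+1]$ the left-hand side of \eqref{decay} is bounded, by Theorem \ref{existence}.
\end{proof}

\end{document}
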